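\documentclass[11pt]{article}
\usepackage[a4paper,margin=0.96in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}

\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}

\title{Asynchronous Collective Tree Exploration:\\ Whiteboards Suffice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In collective tree exploration, $k$ robots start at the root of an unknown tree with $n$ nodes and depth $D$, and have to visit every node. We consider the distributed asynchronous version of the problem: an adversary decides which robot moves next, and the robots communicate only through whiteboards placed at the nodes. The best known algorithms for this version use $2n+\Ocal(k2^kD)$ moves or have competitive ratio $\Ocal(k/\log k)$. We give a deterministic algorithm that uses
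\[2n+\Ocal(k\log^2(k)D)\]
moves. Its regret and its competitive ratio are optimal up to a constant factor, even among randomized algorithms with unrestricted communication. This refutes the exponential gap between distributed and centralized exploration conjectured by Cosson and Massouli\'e. It also lowers the competitive ratio in the synchronous whiteboard model of Fraigniaud, G\k{a}sieniec, Kowalski and Pelc from $\Ocal(k/\log k)$ to $\Ocal(\log^2k)$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents
\clearpage

\section{Introduction}
Collective tree exploration asks how fast $k$ robots can visit all the nodes of a tree that they discover as they go \cite{FGKP06}. It is studied under two forms of communication. In the \emph{centralized} model, whatever one robot learns is immediately known to all. In the \emph{distributed} model, a robot can only read and write on a whiteboard at its current node.

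In asynchronous collective tree exploration (ACTE), the robots move one at a time, in an order chosen by an adversary \cite{Cos24,CM24}. Its distributed version (DACTE) was introduced by Cosson and Massouli\'e \cite{CM25}. In both versions, an algorithm has \emph{regret} $f(k,D)$ if every tree with $n$ nodes and depth $D$ is explored within
\[2n+kf(k,D)\quad\text{moves,}\]
and it is \emph{$c(k)$-competitive} if $c(k)(n+kD)$ moves suffice.

The centralized problem is now settled. Its optimal regret is $\Theta(\log^2(k)D)$, by the lower bound of \cite{CM25} and the recent algorithm of \cite{CM26}. For the distributed problem, the best known regret is $\Ocal(2^kD)$ and the best known competitive ratio is $\Ocal(k/\log k)$ \cite{CM25,CT26}.

\paragraph*{Main results.} We present a deterministic DACTE algorithm with regret $\Ocal(\log^2(k)D)$, and hence with competitive ratio $\Ocal(\log^2k)$. Both guarantees match the lower bound of \cite{CM25}; see Table~\ref{table}. When the robots move synchronously, the algorithm finishes in $2n/k+\Ocal(\log^2(k)D)$ rounds. To our knowledge, this is the first improvement for the synchronous whiteboard model over the original ratio $\Ocal(k/\log k)$ of \cite{FGKP06}.

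\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
Asynchronous exploration & Regret & Competitive ratio\\
\midrule
Lower bound, both models \cite{CM25} & $\Omega(\log^2(k)D)$ & $\Omega(\log^2k)$\\
Centralized algorithm \cite{CM26} & $\Ocal(\log^2(k)D)$ & $\Ocal(\log^2k)$\\
Distributed algorithms \cite{CM25,CT26} & $\Ocal(2^kD)$ & $\Ocal(k/\log k)$\\
Distributed algorithm (this paper) & $\Ocal(\log^2(k)D)$ & $\Ocal(\log^2k)$\\
\bottomrule
\end{tabular}
\caption{Known and new guarantees.}
\label{table}
\end{table}

\paragraph*{Conceptual takeaway.} Two conjectures are made in \cite{CM25}: that distributed exploration is exponentially harder than centralized exploration, and that randomization does not help. Our result refutes the first. For the asynchronous problem it confirms the second, up to a constant factor. Local communication suffices because new discoveries can only make a subtree less attractive. Outdated information therefore errs in a known direction, and the robots that leave a crowded subtree carry enough information to correct it.

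\paragraph*{Related works.} The synchronous problem and both communication models are due to \cite{FGKP06}. The synchronous competitive ratio is $\Omega(\log k/\log\log k)$ \cite{DLS07}. With centralized communication, the ratio $\Ocal(k/\log k)$ was first improved in \cite{Cos24} through the tree-mining game. It was then brought to $\Ocal(\sqrt k)$ with a quadratic regularizer \cite{CM24}, and to $\Ocal(\log^2k)$ with a power regularizer of exponent $1+\Theta(1/\log k)$ \cite{CM26}. These algorithms base their decisions on the current state of the whole team.

With distributed communication, a regret $\Ocal(D^2\log k)$ is obtained in \cite{CMV23}. It is not linear in $D$, and our bound is smaller as soon as $D\gg\log k$. The algorithm of \cite{CM25} makes all robots follow one sequence of targets, produced by a deterministic algorithm for layered graph traversal of width $k$. The optimal ratio for that problem is $\Theta(2^k)$ \cite{CT26}, so a better subroutine cannot improve the resulting bound. The lower bound of \cite{CM25} builds on the one of \cite{BCR23} for randomized layered graph traversal.

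We borrow two ingredients from these works. Our fractional allocation of robots is the minimizer of the power regularizer of \cite{CM26}. As in that paper, movement is charged to the growth of the minimum, and the deletion of a leaf is treated as an infinite elongation. The idea of leaving isolated robots to a depth-first search, and of recording only the children from which no robot has returned, comes from \cite{Cos24,CM25}. What is new is the analysis under outdated and mutually inconsistent information, and a rounding that can be computed from such information. The proof of the upper bound is self-contained.

\paragraph*{Outline of the paper.} Section~\ref{sec:background} defines the fractional allocation and sketches the argument. Section~\ref{sec:results} states the model and the results. Section~\ref{sec:algo} describes the algorithm and Section~\ref{sec:analysis} analyzes it. Three computations on flows are deferred to Appendix~\ref{app}.

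\section{Background and technical overview}\label{sec:background}

\subsection{Notation and definitions}
Throughout, $k\geq2$, $\log$ is the logarithm in base $2$, and
\[q=\lceil\log k\rceil,\qquad\text{so that}\qquad k^{1/q}\leq 2.\]

\textit{Trees.} The unknown tree $T$ has root $r$. A node is named by the sequence of ports that leads to it from $r$. We write $p(u)$ for the parent of $u$, $C_u$ for its set of children, $T_u$ for its subtree, and $d(\cdot,\cdot)$ for the distance. A node is its own ancestor and descendant.

\textit{Records.} A \emph{record at $u$} is a pair $(u,N_u)$ with $N_u\subseteq C_u$. In the algorithm, it will certify that every unvisited node of $T_u$ is a descendant of a member of $N_u$. It is a \emph{fork} if $N_u\neq\emptyset$ and a \emph{deletion} otherwise. A record is \emph{inside} $v$ if its node belongs to $T_v$, and \emph{outside} $v$ otherwise.

\textit{Views.} A \emph{view} is a finite set $V$ of records, at most one per node, with the following property: if $V$ has a record at $u\neq r$, then it has a record at $p(u)$ and $u\in N_{p(u)}$. The \emph{nodes of $V$} are $r$ and the members of the sets $N_u$. A node of $V$ without a record is an \emph{active leaf}. A node $u$ of $V$ is \emph{alive} if $T_u$ contains an active leaf, and \emph{dead} otherwise. If $V\subseteq V'$ are views, every record of $V'\setminus V$ is inside an active leaf of $V$. In particular, a dead node stays dead and gains no record inside it. We only consider views in which $r$ is alive.

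\subsection{Background on power flows}\label{sec:flows}

\paragraph{Resistances and flows.} In a view, the \emph{resistance} of an active leaf $u$ is $R_u=0$. That of any other node is
\[R_u=\Big(\sum_{c\in N_u}(1+R_c)^{-q}\Big)^{-1/q},\]
which is infinite exactly when $u$ is dead. The \emph{flow} is zero at dead nodes. At alive nodes it is given by
\begin{equation}\label{eq:flow}
y_r=k,\qquad y_c=y_u\Big(\frac{R_u}{1+R_c}\Big)^q\quad\text{for }c\in N_u.
\end{equation}
Thus $y_u=\sum_{c\in N_u}y_c$. This is the flow of value $k$ from the root to the active leaves that minimizes $\sum_{u\neq r}y_u^{1+1/q}$, the regularizer of \cite{CM26}. We only use the explicit formulas. The \emph{energy} of the view is $\Phi=k^{1+1/q}R_r$. We write $R_u(V)$, $y_u(V)$, and so on when the view has to be specified.

\paragraph{Adding a record continuously.} A new record at an active leaf $\ell$ raises $R_\ell$ from $0$ to $|N_\ell|^{-1/q}\in(0,1]\cup\{\infty\}$. We often let $R_\ell$ run continuously through this range, with $\ell$ still regarded as an active leaf and all other quantities given by the formulas above. A view together with such an intermediate value of $R_\ell$ is called a \emph{state}. To \emph{replay} a list of records is to add them one after the other in this manner.

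\paragraph{Side conductances.} Let $u=u_0,u_1,\dots,u_d=r$ be the ancestors of $u$. The sequence $\gamma(u)=(\gamma_i(u))_{i\geq1}$ is defined by
\[\gamma_i(u)=\sum_{c\in N_{u_i}\setminus\{u_{i-1}\}}(1+R_c)^{-q}\quad(i\leq d),\qquad\gamma_i(u)=0\quad(i>d).\]
Its value in a view $V$ is written $\gamma(u;V)$. Note that $R_u$ depends only on the records inside $u$, and $\gamma(u)$ only on those outside $u$. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:flows}
When records are added, resistances do not decrease and side conductances do not increase. Moreover, the following holds for every alive node $u$ of a view or state.
\begin{enumerate}[label=(\roman*),itemsep=0em]
\item For every ancestor $v$ of $u$, $R_v\leq R_u+d(u,v)$. If all active leaves of $T_v$ lie in $T_u$, then equality holds and $y_v=y_u$.
\item The heights $h_u=R_uy_u^{1/q}$ satisfy $h_{p(u)}=h_u+y_u^{1/q}$ for $u\neq r$.
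\item The flow $y_u$ is a function of $R_u$ and $\gamma(u)$, and is nonincreasing in each of these variables. If $\gamma(u)\neq0$, it tends to $0$ as $R_u\to\infty$.
\item While a record inside $u$ is added, $R_u$ increases strictly and $d\Phi=y_u^{1+1/q}\,dR_u$.
\end{enumerate}
Finally, every view has energy $\Phi\leq2kD$.
\end{lemma}

\subsection{Technical overview}
Each whiteboard holds a view, which passing robots update. From this view, node $u$ computes an integer \emph{quota} $z_v\approx y_v$ for $v=u$ and for each child $v$. A robot moves up if $T_u$ holds more robots than its quota. Otherwise it moves to a child that is below its quota. There are three difficulties.

\paragraph{Different nodes have different views.} We order all records by the order in which they reach, or would reach, the root. When a record inside $u$ crosses the edge above $u$, everything that $u$ knows about the outside comes earlier in this order. By monotonicity, the flow that $u$ computes is then at most its flow in the replay of all records. This lets us charge every edge to the energy of a single replay.

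\paragraph{One record is evaluated in many views.} As a record travels up, each edge reacts to it according to its own knowledge. A bound on the total change of flow in one view is therefore not enough. We bound the sensitivity of an edge by a quantity that can only decrease when outside records are added, and we evaluate it in the view in which the leaf was created. In that view the leaf has flow at least $4^{-q}$. It follows that only $\Ocal(q)$ distance scales along its path to the root carry significant side branches. Each of them contributes $\Ocal(q)$, which gives the factor $\log^2k$.

\paragraph{Rounding cannot create slack on paths.} If $z_u$ were a fixed rounding of $y_u$, tiny oscillations of the flow could send a robot back and forth along a long path. Nor can each edge use its own hysteresis: a robot is not allowed to wait, so the quotas along a path without branching must be compatible. We give each such path a \emph{clock}, which advances at least as fast as $\ln y_u$ decreases. We then round so that a quota can drop only when the clock ticks. Two paths merge when a side branch dies, and the lower one must switch clocks. That cost is charged to the length of the dead branch.

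\section{Results and extensions}\label{sec:results}

\subsection{Model and results}
We use the DACTE model of \cite{CM25}. The $k$ robots start at $r$. Each node carries a whiteboard, initially empty. Whiteboards, robot memory and local computation are unrestricted. At each step, an adversary who knows the tree and the full state of the system activates one robot. That robot makes a \emph{move}:
\begin{enumerate}[label=\alph*),itemsep=-0.1em]
\item it sees the edges incident to its node;
\item it reads and writes on the whiteboard of that node;
\item it crosses one incident edge, without accessing the whiteboard at the other end.
\end{enumerate}
A node is \emph{visited} once a robot has been activated there, and an edge is \emph{unexplored} until a robot crosses it. The exploration ends when all nodes are visited.

\begin{theorem}\label{th:main}
For every $k\geq2$, there is a deterministic $k$-DACTE algorithm that explores every tree with $n$ nodes and depth $D$ in at most $2n+\Ocal(k\log^2(k)D)$ moves.
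\end{theorem}

The algorithm knows $k$. It does not know $n$ or $D$, and it does not use the identities of the robots. By \cite[Theorem 3.2]{CM25}, an algorithm that always finishes within $c(n+kD)$ moves has $c=\Omega(\log^2k)$, even with centralized communication. We obtain:

\begin{corollary}
The optimal regret of $k$-DACTE, among bounds linear in $D$, is $\Theta(\log^2(k)D)$. Its optimal competitive ratio is $\Theta(\log^2k)$.
\end{corollary}

\subsection{Simple extensions}

\paragraph*{Synchronous moves.} A round in which all robots move amounts to $k$ consecutive moves, where robots sharing a node access its whiteboard in turn \cite[Appendix A]{CM25}. The offline optimum is $\Theta(n/k+D)$ rounds.

\begin{corollary}
In the synchronous whiteboard model, $k$ robots can explore every tree in $\lceil 2n/k\rceil+\Ocal(\log^2(k)D)$ rounds. The competitive ratio is $\Ocal(\log^2k)$.
\end{corollary}

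\paragraph*{Randomized algorithms.} The lower bound of \cite{CM25} extends to randomized algorithms by averaging, so Theorem~\ref{th:main} is optimal among these as well.

\begin{proposition}
Suppose that a randomized centralized algorithm makes at most $c(n+kD)$ moves in expectation, on every tree and against every adversary that sees the positions of the robots. Then $c=\Omega(\log^2k)$.
\end{proposition}
\begin{proof}
In fractional tree traversal, a tree is revealed layer by layer. An online algorithm keeps a probability distribution on the current layer and pays the optimal transport distance between consecutive distributions. We use two facts from \cite{CM25}. First, if the adversary activates each robot until it reaches the current layer, then the empirical distribution of the robots is a fractional algorithm, whose cost is at most $1/k$ times the number of moves (proof of their Lemma 5.2). Second, if a fractional algorithm costs at most $an+bD$ on all instances and $a<1/(w2^{w+1})$ for a positive integer $w$, then $16b+3=\Omega(w^2)$ (their Proposition 5.3, combined with \cite{BCR23}).

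Apply the first fact to each outcome of the random bits, and average the distributions. Transport distance is convex, so the result is a fractional algorithm with $a=c/k$ and $b=c$. Either $c\geq\sqrt k$, or, for large $k$, the second fact applies with $w=\lfloor(\log k)/3\rfloor$.
\end{proof}

\section{A distributed algorithm}\label{sec:algo}

\subsection{Sensitivity of the flow}
The clocks are driven by the following function. For $R\geq0$ and a nonnegative sequence $\gamma$, let
\begin{equation}\label{eq:g}
g(R,\gamma)=q\sum_{i\geq1}\frac{\min\big\{1,\ \sum_{m=1}^{i}\gamma_m(R+m)^q\big\}}{(R+i)(R+i+1)}.
\end{equation}

\begin{lemma}\label{lem:slope}
For every alive node $u$, with $\gamma(u)$ held fixed,
\[-\frac{\partial\ln y_u}{\partial R_u}\leq g(R_u,\gamma(u))\leq\frac q{1+R_u}.\]
\end{lemma}

Since $g$ is nondecreasing in $\gamma$, the first inequality remains true when $\gamma(u)$ is taken from an older view. The next statement shows that this overestimate is affordable. Both statements are proved in Appendix~\ref{app}.

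\begin{proposition}\label{prop:sum}
Let $\ell$ be an active leaf of a view $B$ with $y_\ell(B)\geq4^{-q}$. Let $X$ be a state reached while a record at $\ell$ is added to a view that contains $B$. Then
\[\sum_u g\big(R_u(X),\gamma(u;B)\big)\leq C_0q^2,\]
where $u$ ranges over the ancestors $u\neq r$ of $\ell$ with $y_u(X)\geq1/4$, and $C_0$ is an absolute constant.
\end{proposition}

\subsection{Logs, clocks and quotas}
The whiteboard at $u$ marks the unexplored edges below $u$ and holds the following registers.
\begin{itemize}[itemsep=0em]
\item For each child $c$, a counter $x_c$: the number of robots that left $u$ for $c$ and have not been activated at $u$ since.
\item A list $A_u$ of records inside $u$, in the order in which $u$ learned them. It is empty until $u$ writes its own record, which is its first entry. Entries are only appended.
\item A list $O_u$: the longest log received from $p(u)$. At the root, $O_r$ is the empty list. Elsewhere, $O_u$ is undefined until a log is received.
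\end{itemize}
Node $u$ is \emph{informed} when $O_u$ is defined. Its \emph{log} is then
\[\Lambda_u=\big(O_u,\text{ followed by the entries of $A_u$ that are not in $O_u$}\big).\]
A log will only be sent to a child in $N_u$, and records will only be accepted from such a child. Hence each log is a view, in which the record at a node is listed before the records at its descendants. As a set, $\Lambda_u$ only grows with time.

When $u$ writes a fork, the view $\Lambda_u$ just after this event is the \emph{birth view} $B_c$ of each $c\in N_u$. A copy of it is attached to the fork and travels with it.

\begin{definition}[Clock]
Let $w\neq r$ be alive in a log $\Lambda$. Replay the records of $\Lambda$ inside $w$, so that the resistance of $w$ runs from $0$ to $R_w(\Lambda)$. If the value $R$ is passed while the record at $\ell$ is added, set $g_w(R)=g(R,\gamma(w;B_\ell))$. The \emph{clock} of $w$ is $\int_0^{R_w(\Lambda)}g_w(R)\,dR$.
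\end{definition}

\begin{definition}[Quota]
Let $u\neq r$ be alive in a log. The \emph{head} of $u$ is its highest ancestor $w\neq r$ such that all active leaves of $T_w$ lie in $T_u$. Let $J$ be the clock of the head. For an integer $m\geq1$, put $\delta_m=2^{-\lceil\log m\rceil-2}$. We say that \emph{rank $m$ is open} if
\begin{equation}\label{eq:open}
y_u\,e^{J}\ \geq\ \big(m-\tfrac14\big)\,e^{\delta_m\lfloor J/\delta_m\rfloor},
\end{equation}
and \emph{closed} otherwise. The \emph{quota} $z_u$ is one plus the number of open ranks. A dead node has quota $0$, and $z_r=k$.
\end{definition}

Since $\delta_m\leq1/(4m)$, we have $(m-\frac14)e^{-\delta_m}\geq(m-\frac14)(1-\frac1{4m})>m-\frac12$. Therefore
\begin{equation}\label{eq:window}
y_u\geq m-\tfrac14\quad\Longrightarrow\quad\text{rank $m$ is open}\quad\Longrightarrow\quad y_u>m-\tfrac12,
\end{equation}
and every alive $u\neq r$ satisfies
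\begin{equation}\label{eq:quota}
y_u+\tfrac14<z_u<y_u+\tfrac32.
\end{equation}

\subsection{Formal description}
Algorithm~\ref{alg} specifies one move. At an informed node $u$, all quotas are evaluated in the current log $\Lambda_u$. In particular, they are recomputed after line~\ref{l:write}. An uninformed node uses $z_u=1$ until it writes its record, and $z_u=0$ afterwards.

\begin{algorithm}[ht]
\caption{Move of a robot activated at node $u$}\label{alg}
\begin{algorithmic}[1]
\If{the robot comes from $p(u)$ and carries a log}
\State store this log in $O_u$, unless $O_u$ is defined and at least as long
\EndIf
\If{the robot comes from a child $c$, carrying a list $A$}
\State $x_c\gets x_c-1$
\State if $u$ has written its record, append to $A_u$, in order, the entries of $A$ not yet in $A_u$
\EndIf
\State $x\gets1+\sum_{c\in C_u}x_c$
\If{$u$ has not written its record and $x\leq z_u$}
\If{some edge $(u,c)$ is unexplored}
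\State $x_c\gets1$; go to $c$ carrying nothing; \textbf{end of the move}
\EndIf
\State write the record $(u,N_u)$ in $A_u$, where $N_u=\{c\in C_u:x_c=1\}$\label{l:write}
\EndIf
\If{$x>z_u$}
\State go to $p(u)$ carrying a copy of $A_u$
\Else
\State pick $c\in N_u$ with $x_c<z_c$; \ $x_c\gets x_c+1$; \ go to $c$ carrying a copy of $\Lambda_u$\label{l:down}
\EndIf
\end{algorithmic}
\end{algorithm}

\section{Analysis}\label{sec:analysis}
We prove Theorem~\ref{th:main} through six claims. The first establishes correctness.

\begin{claim}\label{cl:correct}
If $u$ is dead in a view formed of written records, then all of $T_u$ is visited. As long as some node is unvisited, line~\ref{l:down} finds a suitable child.
\end{claim}
\begin{proof}
Only the first robot to descend an edge carries no log. So while a node $c$ is uninformed, at most one robot is activated in $T_c$, and it always computes $x=1$. This robot performs a depth-first search of $T_c$, and writes a deletion at $c$ before it leaves. Now let $u$ write its record, and let $c\in C_u\setminus N_u$. No log has been sent to $c$ and its robot has come back, so $T_c$ is visited. The first assertion follows by induction from the leaves. In particular, $r$ is alive in every log while some node is unvisited.

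At line~\ref{l:down}, node $u$ has a record and $1\leq x\leq z_u$, so $u$ is informed and alive. We check that $z_u\leq\sum_{c\in N_u}z_c$. For $u=r$, this follows from \eqref{eq:quota}. If $u\neq r$ has exactly one alive child, the two nodes have the same flow and the same head, hence the same quota. If it has at least two, then \eqref{eq:quota} gives $\sum_cz_c>y_u+\frac12>z_u-1$, and quotas are integers. In all cases $\sum_cx_c=x-1<\sum_cz_c$, as required. Note also that $x\leq k$, so no robot tries to move up from the root.
\end{proof}

From now on, fix $M$ such that some node is still unvisited after $M$ moves, and consider only these moves. Let $S$ consist of $r$ and the members of all the sets $N_u$ written so far. Let $\Gcal$ be the set of records written at nodes of $S$. Forks are written only at informed nodes, and informed nodes belong to $S$. Thus $\Gcal$ is a view with node set $S$. It contains every log, and its root is alive.

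\subsection{A global order}
We first arrange the records in one sequence that agrees with all logs, in the spirit of the ordering of events in \cite{Lam78}.

\begin{claim}\label{cl:order}
There is a total order on $\Gcal$, whose initial segments are views, such that every log $\Lambda$ held by a node $u$ has the following properties.
\begin{enumerate}[label=(\alph*),itemsep=0em]
\item $\Lambda$ is listed in increasing order.
\item Every record of $\Lambda$ precedes every record of $\Gcal\setminus\Lambda$ that is inside $u$.
\item If $c\in S$ is not a strict ancestor of $u$, then the records of $\Lambda$ inside $c$ form an initial segment of the records of $\Gcal$ inside $c$.
\item $\Lambda$ contains the birth view of each of its nodes other than $r$.
\end{enumerate}
\end{claim}
\begin{proof}
For $c\in N_u$, the entries of $A_u$ inside $c$ always form a prefix of $A_c$. Take the lists after move $M$ and complete them from the leaves of $S$ upwards: for each $c\in N_u$ in turn, append to $A_u$ the missing entries of the completed list of $c$. We order $\Gcal$ by the completed list of $r$. The restriction of this order to the records inside $u$ is the completed list of $u$. So, at all times, $A_u$ is an initial segment of that restriction.

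We prove (a)--(c) by induction on the depth of $u$, together with the fact that the records of $\Lambda_u$ inside $u$ are those of $A_u$. At the root, $\Lambda_r=A_r$ and everything is clear. Otherwise, $O_u$ is an earlier log of $p(u)$. Its records inside $u$ were in $A_{p(u)}$, so they came from $A_u$, which proves the fact. By (b) for $p(u)$, the records of $O_u$ precede all records inside $u$ that are not in $O_u$. Since $A_u$ is an initial segment, this gives (a) and (b). Property (c) follows from the fact if $c\in T_u$, and from (c) for $O_u$ otherwise.

For (d), let a robot travel from an informed node $v$ to a neighbor $u$. Once its message is processed, $\Lambda_u$ contains the log that $v$ held at its departure. This is clear if $v=p(u)$. If $v$ is a child, the robot carries $A_v$, and $O_v$ is an earlier log of $u$. A robot that leaves an uninformed node carries no fork. So, by induction on time, any log that contains a fork also contains the log in which this fork was written.
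\end{proof}

The replay of $\Gcal$ in this order is called the \emph{global replay}. During it, $\Phi$ increases from $0$ to at most $2kD$.

\begin{claim}\label{cl:size}
Every $c\in S\setminus\{r\}$ satisfies $y_c(B_c)\geq4^{-q}$. Moreover, $|S|-1\leq64qkD$.
\end{claim}
\begin{proof}
Let $u$ write a fork with $N=|N_u|\geq1$. Just before, $N+1=x\leq z_u$. So $y_u\geq N-\frac12\geq N/2$ in the log of $u$, by \eqref{eq:quota} or because $u=r$. By Lemma~\ref{lem:slope}, raising $R_u$ from $0$ to $t$ divides $y_u$ by at most $(1+t)^q$. The fork raises $R_u$ to $N^{-1/q}\in[\frac12,1]$ and splits the flow evenly. Each child therefore receives at least $2^{-q-1}\geq4^{-q}$.

By Claim~\ref{cl:order}(b), when the global replay reaches this fork, its view contains the log that $u$ held just before writing it. Hence $y_u\geq N/2$ at that point too, by Lemma~\ref{lem:flows}(iii). While $R_u\leq1/(2q)$, we then have $y_u\geq N/4$, and so $y_u^{1+1/q}\geq N/16$. By Lemma~\ref{lem:flows}(iv), the fork raises $\Phi$ by at least $N/(32q)$. The numbers $N$ add up to $|S|-1$.
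\end{proof}

\subsection{The traffic on one edge}
Let $U_u$ be the number of moves from $u$ to $p(u)$. Robots may be delayed, and may overtake one another, so the two ends of the edge need not agree on anything. We extract a sequence of moves along which their knowledge is nested.

For $u\in S\setminus\{r\}$, we pretend in the analysis that the first robot sent to $u$ carried the log $B_u$. This matters only if that robot moves up from $u$ while $u$ is uninformed. The log of $u$ is then $B_u$ followed by the deletion at $u$. It satisfies Claim~\ref{cl:order}, and it gives $z_u=0$, as in the algorithm.

\begin{claim}\label{cl:chain}
For each $u\in S\setminus\{r\}$, there is a possibly empty chain $V_1\subseteq W_1\subseteq V_2\subseteq\dots\subseteq V_L\subseteq W_L$ such that
\[U_u\leq\sum_{a=1}^L\big(z_u(V_a)-z_u(W_a)\big).\]
Each $V_a$ is a log of $p(u)$ in which $u$ is alive, and each $W_a$ is a log of $u$. The records of $W_a\setminus V_a$ are inside $u$, and those of $V_{a+1}\setminus W_a$ are outside $u$.
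\end{claim}
\begin{proof}
Number the descents from $p(u)$ to $u$ chronologically, and likewise the ascents from $u$ to $p(u)$. A crossing is \emph{received} when its robot is next activated.

Let $V^i$ be the log carried by descent $i$. Let $j(i)$ be the largest index of an ascent received by the time of this descent, or $0$ if there is none. The records of $V^i$ inside $u$ are those carried by ascent $j(i)$. For $i\geq2$, just before the descent, the counter at $p(u)$ satisfies $i-1-j(i)\leq x_u<z_u(V^i)$. As $x_u\geq0$, node $u$ is alive in $V^i$, and
\begin{equation}\label{eq:down}
i-j(i)\leq z_u(V^i).
\end{equation}
Both statements also hold for $i=1$, where $V^1=B_u$ and $j(1)=0$.

Let $W^j$ be the log of $u$ at ascent $j$, and let $i(j)\geq1$ be the largest index of a descent received by then. So $W^j$ is $V^{i(j)}$ together with records inside $u$. Each activation at $u$ consists of one arrival and one departure. Hence the value $x$ computed at ascent $j$ is the number of descents received, minus $j-1$. Since $x>z_u(W^j)$, we get
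\begin{equation}\label{eq:up}
i(j)-j\geq z_u(W^j).
\end{equation}

We have $j(i(j))<j$. Iterating this map from $U_u$ yields indices $0=j_0<j_1<\dots<j_L=U_u$ and $i_a=i(j_a)$ with $j(i_a)=j_{a-1}$. Put $V_a=V^{i_a}$ and $W_a=W^{j_a}$. Subtracting \eqref{eq:up} from \eqref{eq:down} gives $j_a-j_{a-1}\leq z_u(V_a)-z_u(W_a)$, and we sum over $a$. Finally, descent $i_{a+1}$ comes after descent $i_a$, and $j(i_{a+1})=j_a$. So $V_{a+1}$ contains $W_a$ and has the same records inside $u$.
\end{proof}

Fix such a chain for each $u$. A \emph{period} of $u$ is a maximal interval of indices $a$ on which the head of $u$ in $V_a$ is constant. Let $K_u$ be the number of periods.

\begin{claim}\label{cl:periods}
$\sum_{u\in S\setminus\{r\}}K_u\leq9(|S|-1)$.
\end{claim}
\begin{proof}
We show that there are at most $8(|S|-1)$ changes of head. Heads only move upwards. Suppose that the head of $u$ is $w$ in $V_a$ and is higher in $V_{a+1}$, and put $v=p(w)$. Then $v$ has a child $c\neq w$ that is alive in $V_a$. In $V_{a+1}$, all active leaves of $T_v$ lie in $T_u$, so $c$ is dead. We pick one such $c$ and say that $u$ \emph{charges} $c$. A node charges a given $c$ at most once. Let $\ell_c$ be the node of the last record of $\Gcal$ inside $c$. We will use the following observation:
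\begin{equation}\label{eq:last}
\text{if $u$ charges $c$ and $u$ is dead in $\Gcal$, then the last record inside $p(c)$ is inside $u$.}
\end{equation}
Indeed, some records inside $v=p(c)$ are then missing from $V_{a+1}$. They are all inside $u$, and they follow the records of $V_{a+1}$ by Claim~\ref{cl:order}(b).

\emph{The nodes that charge $c$ lie on one downward path from $v$.} Suppose that two of them have disjoint subtrees. Each is then dead in a view of the chain of the other, hence in $\Gcal$. By \eqref{eq:last}, the last record inside $v$ is inside both, which is impossible.

\emph{They are within distance $8d(v,\ell_c)$ of $v$.} Let $u$ charge $c$ at index $a$. Node $c$ is alive in $V_a$ and dead in $\Gcal$. By Claim~\ref{cl:order}(c), the record at $\ell_c$ is missing from $V_a$, and therefore from $B_u\subseteq V_a$. So $B_u$ has an active leaf on the path from $c$ to $\ell_c$, and $R_c(B_u)\leq d(c,\ell_c)$. In the view $B_u$, all flows between $v$ and $u$ are at least $4^{-q}$, by Claim~\ref{cl:size}. Lemma~\ref{lem:flows}(ii), applied in this view, gives
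\[\tfrac14d(v,u)\leq h_v=(1+R_c)\,y_c^{1/q}\leq2d(v,\ell_c).\]

\emph{The paths from $p(c)$ to $\ell_c$, over all charged $c$, are edge-disjoint.} Suppose that the paths of $c\neq c'$ share an edge $(p(b),b)$. Then $\ell_c=\ell_{c'}$, since both are the node of the last record inside $b$. So one of the two nodes, say $c'$, is a strict ancestor of the other. The record at $\ell_c$ is then the last one inside $p(c)$. But $c'$ is dead in $\Gcal$, and hence so is any node that charges $c$. This contradicts \eqref{eq:last}.

The number of charges is therefore at most $\sum_c8d(p(c),\ell_c)\leq8(|S|-1)$.
\end{proof}

We now compare the chain of $u$ with the global replay. From here on, $g_u$ denotes the function obtained by applying the definition of the clock to the ordered list $\Gcal$. It is defined on $[0,R_u(\Gcal))$, also when $R_u(\Gcal)=\infty$. Apart from finitely many values, each $R$ in this range is the resistance of $u$ in exactly one state of the global replay. Let $\bar y_u(R)$ be the flow at $u$ in that state, and let
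\[I_u=\int_0^{R_u(\Gcal)}\one\{\bar y_u(R)\geq\tfrac14\}\ \bar y_u(R)\,g_u(R)\,dR.\]

\begin{claim}\label{cl:ticks}
For every $u\in S\setminus\{r\}$, we have $U_u\leq1+(q+1)K_u+64I_u$.
\end{claim}
\begin{proof}
Fix a period, with head $w$, and put $j=d(u,w)$. For $a$ in the period, \emph{step $a$} is the replay of $W_a\setminus V_a$, in the global order, starting from $V_a$. The head stays equal to $w$ as long as $u$ is alive, because the records outside $u$ do not change. By Claim~\ref{cl:order}(c), the records inside $u$ are added exactly as in the global replay. We parametrize step $a$ by $R=R_u$, which runs from $R_u(V_a)$ to $R_u(W_a)$. The ranges of consecutive steps are adjacent. Let $y(R)$ be the flow at $u$. It is continuous within a step, and by Lemma~\ref{lem:flows}(iii) it can only jump upwards between steps.

\emph{The clock.} In every view met during step $a$, the missing records inside $w$ are all inside $u$. By Claim~\ref{cl:order}(b), they follow the records that are present. So the records inside $w$ are also added exactly as in the global replay. Moreover, $R_w=R+j$ and $y_w=y(R)$ by Lemma~\ref{lem:flows}(i). By Claim~\ref{cl:order}(a), the clocks used to compute $z_u(V_a)$ and $z_u(W_a)$ are therefore values of one continuous nondecreasing function,
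\[J(R)=\int_0^{R+j}g_w(R')\,dR'.\]
Suppose that the record at $\ell$ is being added, so that $J'(R)=g(R+j,\gamma(w;B_\ell))$. We claim that
\begin{equation}\label{eq:three}
y(R)\leq\bar y_u(R),\qquad J'(R)\leq g_u(R),\qquad-(\ln y)'(R)\leq J'(R).
\end{equation}
For the first inequality, the records of $V_a$ precede the one being added, by Claim~\ref{cl:order}(b). They are thus present in the global replay, and Lemma~\ref{lem:flows}(iii) applies. For the second, $\gamma_i(w)=\gamma_{i+j}(u)$, so $g(R+j,\gamma(w;B_\ell))$ is obtained from $g(R,\gamma(u;B_\ell))$ by dropping the terms with $i\leq j$ or $m\leq j$ in \eqref{eq:g}. For the third, $B_\ell\subseteq W_a$ by Claim~\ref{cl:order}(d). The current side conductances of $w$ are those of $W_a$, hence at most $\gamma(w;B_\ell)$, and we apply Lemma~\ref{lem:slope} to $w$. It follows that $ye^J$ is nondecreasing over the whole period.

\emph{Closings.} Use \eqref{eq:open} to declare ranks open or closed at every point of a step. A \emph{closing} is a pair $(a,m)$ such that rank $m$ is open at the start of step $a$ and closed at some point of it. If $u$ is alive in $W_a$, then $z_u(V_a)-z_u(W_a)$ is at most the number of closings in step $a$. If $u$ is dead in $W_a$, then $a=L$. In that case $\gamma(u)\neq0$, since the root is alive, so $y(R)\to0$ and every rank closes. The same bound then holds with an additional $1$.

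Consider a closing $(a,m)$. During the step, the left side of \eqref{eq:open} is continuous and nondecreasing. The right side changes only when $J$ reaches a new multiple of $\delta_m$. So the rank first closes at a point $R^*>R_u(V_a)$ at which $J$ reaches some multiple $\theta$ of $\delta_m$ for the first time. By \eqref{eq:window} and continuity,
\[m-\tfrac12\leq y(R^*)<m-\tfrac14.\]
Thus $\theta$ determines $R^*$, the step and the rank. Different closings of the period have different values of $\theta$. Since $ye^J$ is nondecreasing, all points of the period with $J\in(\theta,\theta+\delta_m)$ satisfy
\[y\geq(m-\tfrac12)e^{-1/4}\geq m/4.\]

\emph{Counting.} We have $m\leq k$, so the level $\lambda=\lceil\log m\rceil$ of a closing belongs to $\{0,\dots,q\}$. For closings of level $\lambda$, the intervals $(\theta,\theta+\delta_m)$ have length $2^{-\lambda-2}$ and are disjoint. All but at most one of them lie within the range of $J$ on the period. On each of these, $y\geq\max\{1/4,2^\lambda/8\}$. The number of closings in the period is therefore at most
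\[\sum_{\lambda=0}^q\Big(1+2^{\lambda+2}\int\one\big\{y\geq\max\{\tfrac14,\tfrac{2^\lambda}8\}\big\}\,dJ\Big)\leq q+1+64\int\one\{y\geq\tfrac14\}\,y\,dJ.\]
The periods cover ranges of $R$ with disjoint interiors. We sum over them, and conclude with \eqref{eq:three} and Claim~\ref{cl:chain}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
We first bound $\sum_uI_u$. If $\bar y_u\geq1/4$, then $\bar y_u\leq4\bar y_u^{1+1/q}$, so Lemma~\ref{lem:flows}(iv) gives $\bar y_u\,dR_u\leq4\,d\Phi$. Consider the part of the global replay that adds the record at some $\ell\neq r$. It contributes to $I_u$ only for ancestors $u$ of $\ell$. Its view contains $B_\ell$ by Claim~\ref{cl:order}(b), and $y_\ell(B_\ell)\geq4^{-q}$ by Claim~\ref{cl:size}. Proposition~\ref{prop:sum} thus applies to each of its states. The record at $r$ contributes nothing. Hence
\[\sum_{u\in S\setminus\{r\}}I_u\leq4C_0q^2\,\Phi(\Gcal)\leq8C_0q^2kD.\]
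Together with Claims~\ref{cl:size}, \ref{cl:periods} and~\ref{cl:ticks}, this yields
\[\sum_{u\in S\setminus\{r\}}(U_u-1)\leq9(q+1)\cdot64qkD+512C_0q^2kD=\Ocal(q^2kD).\]
At most one robot is ever sent to a node $u\notin S$, so $U_u\leq1$ for such nodes. Finally, the number of downward moves exceeds the number of upward moves by the total depth of the robots, which is at most $kD$. Therefore
\[M\leq2\sum_{u\neq r}U_u+kD\leq2(n-1)+\Ocal(k\log^2(k)D).\]
This holds whenever a node is unvisited after $M$ moves, which proves the theorem.\qed

\section{Conclusion}
Asynchronous collective tree exploration has regret $\Theta(\log^2(k)D)$ and competitive ratio $\Theta(\log^2k)$. These orders are the same for centralized and distributed communication, and for deterministic and randomized algorithms.

Two questions remain open. In the synchronous setting, the deterministic competitive ratio now lies between $\Omega(\log k/\log\log k)$ and $\Ocal(\log^2k)$ in both communication models, and its order is not known in either. Also, our algorithm makes free use of the unbounded memory and computation that the model allows. It would be interesting to achieve the same guarantee with small whiteboards and short messages.

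\appendix

\section{Proof of lemmas}\label{app}

\subsection{Lemma from Section~\ref{sec:background}}

\begin{proof}[Proof of Lemma~\ref{lem:flows}]
A new record raises the resistance of one leaf, and $R_u$ is nondecreasing in the resistances of the children of $u$. This proves the first sentence. Next, $R_{p(u)}\leq1+R_u$. If $u$ is the only alive child, then equality holds and $y_{p(u)}=y_u$. This gives (i). Applying (i) to an active leaf of a view gives $R_r\leq D$, and so $\Phi\leq2kD$. Equation~\eqref{eq:flow} says that $h_{p(u)}=(1+R_u)y_u^{1/q}$, which is (ii).

Let $u=u_0,\dots,u_d=r$ be the ancestors of $u$, and let $\gamma=\gamma(u)$. By \eqref{eq:flow}, the children of $u_i$ other than $u_{i-1}$ receive a total flow $\gamma_ih_{u_i}^q$. So $Y_i=y_{u_{i-1}}/y_u$ and $H_i=h_{u_i}/y_u^{1/q}$ satisfy
\begin{equation}\label{eq:rec}
H_0=R_u,\qquad Y_1=1,\qquad H_i=H_{i-1}+Y_i^{1/q},\qquad Y_{i+1}=Y_i+\gamma_iH_i^q,
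\end{equation}
and $y_u=k/Y_{d+1}$. All terms of this recursion are nondecreasing in $R_u$ and $\gamma$, and $Y_{d+1}\geq\gamma_iR_u^q$ for every $i$. This proves (iii).

For (iv), let $\rho_i=1+R_{u_{i-1}}$, and let $\pi_i=y_{u_{i-1}}/y_{u_i}$. Then
\begin{equation}\label{eq:pi}
\pi_i=\frac1{1+\gamma_i\rho_i^q},\qquad R_{u_i}=(\rho_i^{-q}+\gamma_i)^{-1/q}=\rho_i\pi_i^{1/q},\qquad\frac{\partial R_{u_i}}{\partial\rho_i}=\pi_i^{1+1/q}.
\end{equation}
By the chain rule, $\partial R_v/\partial R_u=(y_u/y_v)^{1+1/q}>0$ for every ancestor $v$ of an alive node $u$. Both parts of (iv) follow.
\end{proof}

\subsection{Statements from Section~\ref{sec:algo}}

\begin{proof}[Proof of Lemma~\ref{lem:slope}]
We keep the notation of \eqref{eq:pi}. Put $R=R_u$, $\pi_i=1$ for $i>d$, and $P_i=\prod_{m<i}\pi_m$. From $\rho_1=R+1$ and $\rho_{i+1}=1+\rho_i\pi_i^{1/q}$, induction gives
\[P_i^{1/q}(R+i)\leq\rho_i\leq R+i.\]
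We also have $y_u=k\prod_i\pi_i$, $\partial\rho_i/\partial R=P_i^{1+1/q}$ and $-\partial\ln\pi_i/\partial\rho_i=q(1-\pi_i)/\rho_i$. Therefore
\[-\frac{\partial\ln y_u}{\partial R}=q\sum_{i=1}^d\frac{(1-\pi_i)P_i^{1+1/q}}{\rho_i}\leq q\sum_{i\geq1}\frac{P_i-P_{i+1}}{R+i}=q\sum_{i\geq1}\frac{1-P_{i+1}}{(R+i)(R+i+1)},\]
where the last step is a summation by parts. The numerator $1-P_{i+1}$ is at most $1$. It is also at most $\sum_{m\leq i}(1-\pi_m)\leq\sum_{m\leq i}\gamma_m(R+m)^q$. This proves the first inequality. For the second, bound each numerator in \eqref{eq:g} by $1$; the sum telescopes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sum}]
Let $\ell=u_0,\dots,u_d=r$ be the ancestors of $\ell$, and let $\gamma=\gamma(\ell;B)$. For $s\geq0$, the weight of the side branches at scale $2^s$ is
\[\sigma_s=\sum_{2^s\leq m<2^{s+1}}\gamma_mm^q.\]

\emph{Few scales are significant.} We first show that
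\begin{equation}\label{eq:scales}
\sum_{s\geq0}\min\{1,\sigma_s\}\leq12q.
\end{equation}
Consider the recursion \eqref{eq:rec} for $\ell$ in the view $B$, continued for all $i\geq1$. Here $H_0=0$, and $Y_i$ is nondecreasing with $1\leq Y_i\leq k/y_\ell(B)\leq8^q$. The averages $\mu_i=\frac1i\sum_{m\leq i}\log Y_m$ are then nondecreasing, and $0\leq\mu_i\leq\log Y_i\leq3q$. The inequality of arithmetic and geometric means gives $H_i^q\geq i^q2^{\mu_i}$. Hence
\[Y_{2^{s+1}}=Y_{2^s}+\sum_{2^s\leq i<2^{s+1}}\gamma_iH_i^q\geq(1+\sigma_s)2^{\mu_{2^s}},\]
and so
\[\mu_{2^{s+2}}\geq\tfrac12\mu_{2^{s+1}}+\tfrac12\log Y_{2^{s+1}}\geq\mu_{2^s}+\tfrac12\log(1+\sigma_s).\]
Summing separately over even and odd $s$ gives $\sum_s\log(1+\sigma_s)\leq12q$. This implies \eqref{eq:scales}, because $\min\{1,\sigma\}\leq\log(1+\sigma)$.

\emph{Resistances are comparable to distances.} Let $j_0$ be the least index with $y_{u_{j_0}}(X)\geq1/4$. Flows do not decrease towards the root, so the sum to be bounded is over the nodes $u_j$ with $j_0\leq j<d$. Write $R_j=R_{u_j}(X)$ and $t=R_{j_0}$. In $B$, all flows on the path lie in $[4^{-q},k]$. By monotonicity and Lemma~\ref{lem:flows}(ii),
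\[t\geq R_{u_{j_0}}(B)\geq\tfrac12h_{u_{j_0}}(B)\geq j_0/8.\]
In $X$, the flows at $u_j$ for $j\geq j_0$ lie in $[1/4,k]$. For these $j$, Lemma~\ref{lem:flows}(i) and (ii) give
\[t+j\ \geq\ R_j\ \geq\ \tfrac12h_{u_j}(X)\ \geq\ \frac{t+j-j_0}8\ \geq\ \frac{t+j}{72},\]
where the last inequality uses $8t+8j\geq9j_0$. Since $\gamma_m(u_j;B)=\gamma_{m+j}$, a shift of indices in \eqref{eq:g} yields
\[g(R_j,\gamma(u_j;B))\leq72^2q\,b_j,\qquad\text{where}\quad b_j=\sum_{i>j}\frac{\min\big\{1,\ \sum_{j<m\leq i}\gamma_m(t+m)^q\big\}}{(t+i)^2}.\]

\emph{Summation.} We always have $b_j\leq\sum_{i\geq1}(t+i)^{-2}\leq2/(t+1)$. There are at most $q(t+1)$ indices $0\leq j\leq qt$, so they contribute at most $2q$ to $\sum_jb_j$. For $m>j>qt$, we have $(t+m)^q\leq e\,m^q$. The block $[2^s,2^{s+1})$ meets $(j,i]$ only if $j<2^{s+1}$ and $i\geq2^s$. By subadditivity of $\min\{1,\cdot\}$ and by \eqref{eq:scales},
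\[\sum_{j>qt}b_j\leq e\sum_{s\geq0}\min\{1,\sigma_s\}\cdot2^{s+1}\sum_{i\geq2^s}\frac1{i^2}\leq4e\sum_{s\geq0}\min\{1,\sigma_s\}\leq48e\,q.\]
The proposition follows with $C_0=72^2(2+48e)$.
\end{proof}

\end{document}
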